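\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.7cm,right=2.7cm,top=3cm,bottom=3cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\bd}{\mathbf d}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\title[The Bahri--Coron theorem for the $p$-Laplacian]{The Bahri--Coron theorem for the critical $p$-Laplace equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{\it 2020 Mathematics Subject Classification: 35J92, 35B33, 58E05}

\begin{document}

\begin{abstract}
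We prove that $-\Delta_p u=u^{p^*-1}$ has a positive solution in $W^{1,p}_0(\Omega)$ for every $1<p<N$ and every bounded Lipschitz domain $\Omega\subset\R^N$ with nontrivial reduced homology. This extends to all $p$ the theorem of Bahri and Coron for $p=2$. In dimensions two and three it is enough that $\Omega$ is not contractible.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $\Omega$ be a bounded domain of $\R^N$. This paper is about the existence of weak solutions to
\begin{equation}\nonumber
\mathcal P^*_\Omega\,:=\qquad
\begin{cases}
-\Delta_p u=u^{p^*-1}&\text{in }\Omega\\
u>0&\text{in }\Omega\\
u\in W^{1,p}_0(\Omega),
\end{cases}
\end{equation}
where $1<p<N$ and $p^*=\frac{Np}{N-p}$. Such solutions are locally of class $C^{1,\alpha}$, see \cite{Di,GV,To}.\\

\noindent The loss of compactness in $\mathcal P^*_\Omega$ is governed by the positive solutions of the same equation in
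\[
\mathcal D^{1,p}(\R^N)=\{u\in L^{p^*}(\R^N)\,:\,|\nabla u|\in L^p(\R^N)\}.
\]
These are exactly the translates of the \emph{bubbles}
\begin{equation}\label{bubble}
U_\eps(x)=\eps^{-\frac{N-p}{p}}\,U\Big(\frac x\eps\Big),\qquad U(x)=c_{N,p}\big(1+|x|^{\frac p{p-1}}\big)^{-\frac{N-p}{p}},\qquad \eps>0 .
\end{equation}
This classification is proved in \cite{CGS} for $p=2$, in \cite{DMMS,Ve} for $p<2$, and by Sciunzi \cite{Sc} for $p>2$. It has recently been shown to hold with no energy assumption \cite{Zh}. The bubbles are the extremals of the Sobolev inequality $S\|u\|_{p^*}^p\le\|\nabla u\|_p^p$ (see \cite{Ta}), and they all have the same energy
\begin{equation}\label{kappa}
\kappa:=\int_{\R^N}|\nabla U|^p=\int_{\R^N}U^{p^*}=S^{N/p}.
\end{equation}

\noindent For $p=2$ the solvability of $\mathcal P^*_\Omega$ depends on the shape of the domain. There is no solution if $\Omega$ is star-shaped \cite{Po}, and there is one if $\Omega$ is an annulus \cite{KW}. Using the compactness theorem of Struwe \cite{St}, Coron \cite{Co} found a solution in domains with a small hole. Bahri and Coron \cite{BC} then proved that a solution exists in every smooth bounded domain such that $H_d(\Omega;\Z_2)\ne0$ for some $d\ge1$.\\

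\noindent For $p\ne2$, nonexistence in smooth star-shaped domains is due to Guedda and V\'eron \cite{GV}, and the analogue of Struwe's theorem to Mercuri and Willem \cite{MW}; see \cite{Me1,Me2} for recent work on nonexistence and bubbling. Mercuri and Pacella \cite{MP} obtained solutions under symmetry assumptions. Mercuri, Sciunzi and Squassina \cite{MSS} extended Coron's small hole theorem to the values of $p$ for which the classification \eqref{bubble} was then available. To our knowledge, the theorem of Bahri and Coron has not been proved for any $p\neq2$. Its proof rests on an expansion, in terms of the Green function, of the energy of a sum of many projected bubbles, and on a Hilbert space parametrization of the functions close to such sums. Both use the linearity of the Laplacian.\\

\noindent We prove the theorem in the whole range $1<p<N$.

\begin{theorem}\label{main}
Let $1<p<N$ and let $\Omega\subset\R^N$ be a bounded Lipschitz domain such that $H_j(\Omega;\Z)\neq0$ for some $j\ge1$. Then $\mathcal P^*_\Omega$ has a solution.

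In particular, if $N=2$ or $N=3$, then $\mathcal P^*_\Omega$ has a solution in every bounded Lipschitz domain that is not contractible.
\end{theorem}

The topological hypothesis is implied by that of \cite{BC}, and no symmetry or smallness is required. Some regularity of the boundary is necessary, since a punctured ball has the same space $W_0^{1,p}$ as the ball. For $N\ge4$ the theorem does not cover noncontractible domains with trivial reduced homology.

We also bound the energy of the solution in geometric terms, see Theorem \ref{existence}. The proof is organized as follows.

\begin{itemize}
\item[i)] In Section \ref{sec2} we pass to a dual functional $E$, in the spirit of \cite{CE}, defined on a space of probability densities. The nonlinear inverse iteration (compare \cite{HL}) replaces the gradient flow. If there is no solution, the classification \eqref{bubble} shows that the iteration can slow down only near an integer level $k$, and only near sums of $k$ equal Dirac masses (Theorem \ref{compactness}). This information replaces the parametrization used in \cite{BC}.\\

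\item[ii)] In Section \ref{sec3} we show that, for $m$ large, all convex combinations of $m$ bubble densities centered in a given compact set lie strictly below the level $m$ (Theorem \ref{energy}). This is the main new step. We never add bubbles. The dual functional is tested with their $\ell^p$ norm when they overlap, and with their pointwise maximum when they do not. Taking the maximum discards part of each tail, and the energy saved has exactly the order of the interaction.\\

\item[iii)] In Section \ref{sec4} we run an induction on the spaces of formal barycenters. The scheme is that of Bahri and Coron \cite{BC}. We give a complete proof in cohomology, which also allows odd torsion, and we deduce Theorem \ref{main}.
\end{itemize}

\section{Preliminary results and compactness}\label{sec2}

From now on $\Omega$ is a bounded Lipschitz domain, that is, a bounded connected open set which near each boundary point is the epigraph of a Lipschitz function in suitable coordinates. Functions on $\Omega$ are extended by zero. We write $q=p^*$ and denote by $p'$, $q'$ the conjugate exponents, so that
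\begin{equation}\label{exponents}
\frac1{q'}-\frac1{p'}=\frac1p-\frac1q=\frac1N .
\end{equation}
We use the strong maximum principle in the following form \cite{Tr}: a nonnegative weak supersolution of $-\Delta_pu=0$ in a domain is either positive or identically zero.

For $f\in L^{q'}(\Omega)$ let
\[
\Phi(f)=\max\Big\{\int_\Omega f\varphi\,:\,\varphi\in W^{1,p}_0(\Omega),\ \|\nabla\varphi\|_p\le1\Big\},
\]
and define
\[
X=\{f\in L^{q'}(\Omega)\,:\,f\ge0,\ \|f\|_{q'}=1\},\qquad E(f)=\kappa^{-1}\Phi(f)^{-N}\quad\text{for }f\in X.
\]
The functional $E$ is continuous on $X$, and $E\ge1$ by the H\"older and Sobolev inequalities.

Let $f\in X$. By uniform convexity, the maximizer $v_f$ in the definition of $\Phi(f)$ is unique and depends continuously on $f$ in $W^{1,p}_0(\Omega)$. Since $|v_f|$ is also a maximizer, we have
\[
v_f\ge0,\qquad \|\nabla v_f\|_p=1,\qquad -\Delta_pv_f=f/\Phi(f).
\]
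We define a continuous map $T:X\to X$ by
\[
Tf=\big(v_f/\|v_f\|_q\big)^{q-1}.
\]
H\"older's inequality gives
\begin{equation}\label{chain}
\Phi(f)=\int fv_f\le\|v_f\|_q=\int (Tf)\,v_f\le\Phi(Tf).
\end{equation}

\begin{lemma}\label{homotopy}
Every iterate $T^n$ is homotopic to the identity of $X$ through maps that do not increase $E$.
\end{lemma}

\begin{proof}
For $0\le s\le1$ let $g_s=(1-s)f+sTf$. Then $0<\|g_s\|_{q'}\le1$, and $\int g_sv_f\ge\Phi(f)$ by \eqref{chain}. Hence $\Phi(g_s/\|g_s\|_{q'})\ge\Phi(f)$. This is the claim for $n=1$, and the general case follows by composition.
\end{proof}

The next result excludes concentration at the scale of the distance to the boundary. For smooth epigraphs and $p=2$ it goes back to \cite{EL}, and for half-spaces it is proved in \cite{MW}. The proof below needs no boundary regularity of the solution.

\begin{theorem}\label{epigraph}
Let $g:\R^{N-1}\to\R$ be Lipschitz and let $G=\{x_N>g(x')\}$. Suppose that $w\in\mathcal D^{1,p}(\R^N)$ is nonnegative, vanishes a.e.\ outside $G$, and solves $-\Delta_pw=w^{q-1}$ in $G$. Then $w=0$.
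\end{theorem}

\begin{proof}
Every function of $\mathcal D^{1,p}(\R^N)$ that vanishes outside $G$ is an admissible test function, as one sees by translating it upwards, cutting off and mollifying.

We first improve the integrability of $w$, as in \cite{BK}. Let $\beta,L,M>0$ and $w_L=\min\{w,L\}$. Testing with $ww_L^{p\beta}$ gives
\[
\frac{S}{(1+\beta)^p}\,\|ww_L^\beta\|_q^p\le\int w^qw_L^{p\beta}\le M^{p\beta}\int w^q+\Big(\int_{\{w>M\}}w^q\Big)^{p/N}\|ww_L^\beta\|_q^p .
\]
We fix $M$ so large that the last term can be absorbed, and let $L\to\infty$. Thus $w\in L^r$ for all $q\le r<\infty$. Since $p'>q'$, it follows that $w^{q-1}\in L^{p'}$ and $w^q\in W^{1,1}(\R^N)$.

For $t>0$ let $w^t(x)=w(x-te_N)$, and set
\[
b(\xi,\eta)=\tfrac1p|\eta|^p-\tfrac1p|\xi|^p-|\xi|^{p-2}\xi\cdot(\eta-\xi)\ge0 .
\]
We test the equation with $w^t-w$ and use that $\|\nabla w^t\|_p=\|\nabla w\|_p$. As $(w-w^t)/t\to\partial_Nw$ in $L^p$ when $t\to0$, we obtain
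\[
\frac1t\int b(\nabla w,\nabla w^t)=\int w^{q-1}\,\frac{w-w^t}{t}\ \longrightarrow\ \frac1q\int\partial_N(w^q)=0 .
\]
In the layer $G_t=\{0<x_N-g(x')<t\}$ we have $\nabla w^t=0$, so that $b(\nabla w,\nabla w^t)=|\nabla w|^p/p'$ there. Therefore
\[
\int_{G_t}|\nabla w|^p=o(t).
\]
Now take $\psi\in C_c^\infty(\R^N)$ and test with $\psi\eta_t$, where $\eta_t=\min\{1,(x_N-g(x'))^+/t\}$. The term containing $\nabla\eta_t$ is bounded by
\[
\frac Ct\Big(\int_{G_t}|\nabla w|^p\Big)^{1/p'}|G_t\cap\supp\psi|^{1/p}=o(1).
\]
Letting $t\to0$ we find that $w$ solves the equation in all of $\R^N$. Since $w$ vanishes on an open set, $w=0$.
\end{proof}

We recall the profile decomposition of Solimini \cite{So} and Jaffard \cite{Ja}. Let $(u_n)$ be bounded in $\mathcal D^{1,p}(\R^N)$. Along a subsequence, there are at most countably many nonzero functions $w_j\in\mathcal D^{1,p}(\R^N)$, scales $\lambda_{j,n}>0$ and points $x_{j,n}$ such that
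\begin{gather}
\lambda_{j,n}^{N/q}\,u_n(x_{j,n}+\lambda_{j,n}\,\cdot\,)\rightharpoonup w_j\quad\text{in }\mathcal D^{1,p}(\R^N),\label{prof1}\\
\frac{\lambda_{i,n}}{\lambda_{j,n}}+\frac{\lambda_{j,n}}{\lambda_{i,n}}+\frac{|x_{i,n}-x_{j,n}|}{\lambda_{i,n}}\to\infty\quad\text{for }i\ne j,\label{prof2}\\
\lim_{J\to\infty}\limsup_{n\to\infty}\Big\|u_n-\sum_{j\le J}w_{j,n}\Big\|_q=0,\qquad w_{j,n}:=\lambda_{j,n}^{-N/q}w_j\Big(\frac{\cdot-x_{j,n}}{\lambda_{j,n}}\Big).\label{prof3}
\end{gather}
By \eqref{prof2}, $\int|w_{i,n}|^{q-1}|w_{j,n}|\to0$ for $i\ne j$. Hence \eqref{prof3} implies
\begin{equation}\label{prof4}
\lim_{J\to\infty}\limsup_{n\to\infty}\Big\||u_n|^q-\sum_{j\le J}|w_{j,n}|^q\Big\|_1=0 .
\end{equation}

Let $\mathcal M$ be the set of Borel probability measures on $\overline\Omega$, with the distance
\[
\bd(\mu,\nu)=\sup\Big\{\int\psi\,d(\mu-\nu)\,:\,\operatorname{Lip}\psi\le1\Big\}.
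\]
This distance induces the weak topology, and its balls are convex. We define a continuous map $\mu:X\to\mathcal M$ and compact sets $\cS_k\subset\mathcal M$ by
\[
\mu(f)=f^{q'}dx,\qquad \cS_k=\Big\{\frac1k\sum_{i=1}^k\delta_{x_i}\,:\,x_1,\dots,x_k\in\overline\Omega\Big\}.
\]
The points $x_i$ need not be distinct, so $\cS_k$ is the $k$-th symmetric product of $\overline\Omega$.

\begin{theorem}\label{compactness}
Assume that $\mathcal P^*_\Omega$ has no solution with $\|\nabla u\|_p^p<m\kappa$. Let $f_n\in X$ satisfy
\[
E(f_n)\to e<m\qquad\text{and}\qquad E(f_n)-E(Tf_n)\to0 .
\]
Then $e$ is a positive integer $k$, and $\bd(\mu(f_n),\cS_k)\to0$.
\end{theorem}

\begin{proof}
It is enough to prove this along a subsequence. Let $v_n=v_{f_n}$. By \eqref{chain}, both $\Phi(f_n)$ and $\|v_n\|_q$ tend to $(\kappa e)^{-1/N}$. Pairing $f_n+Tf_n$ with $v_n/\|v_n\|_q$, we get $\|f_n+Tf_n\|_{q'}\to2$. By uniform convexity, $\|f_n-Tf_n\|_{q'}\to0$. Using \eqref{exponents}, we see that the nonnegative functions $u_n=(\kappa e)^{1/p}v_n$ satisfy
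\begin{equation}\label{PS}
-\Delta_pu_n=u_n^{q-1}+h_n,\qquad\|h_n\|_{q'}\to0,\qquad\|\nabla u_n\|_p^p=\kappa e,\qquad\|u_n^q-\kappa e\,f_n^{q'}\|_1\to0 .
\end{equation}

Let $\tilde u_n=\lambda_n^{N/q}u_n(x_n+\lambda_n\,\cdot\,)$ be any rescaling with $\tilde u_n\rightharpoonup w$, and let $\Omega_n=(\Omega-x_n)/\lambda_n$. Then $w\ge0$. We claim that $-\Delta_pw=w^{q-1}$ in every open set $G$ whose compact subsets are eventually contained in $\Omega_n$. We argue as in \cite{BM}. The first three properties in \eqref{PS} are scale invariant. We test the equation of $\tilde u_n$ with $\eta\,\Theta(\tilde u_n-w)$, where $0\le\eta\in C_c^\infty(G)$ and $\Theta$ is the truncation at the levels $\pm1$. Since $\Theta(\tilde u_n-w)$ tends to zero strongly in $L^q_{loc}$ and weakly in $W^{1,p}_{loc}$, we get
\[
\int_{\{|\tilde u_n-w|<1\}}\eta\,\big(|\nabla\tilde u_n|^{p-2}\nabla\tilde u_n-|\nabla w|^{p-2}\nabla w\big)\cdot\nabla(\tilde u_n-w)\to0 .
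\]
So $\nabla\tilde u_n\to\nabla w$ a.e.\ in $G$ along a subsequence, and the claim follows.

In particular, any weak limit of $u_n$ in $W^{1,p}_0(\Omega)$ is a nonnegative solution with energy at most $\kappa e<m\kappa$. By the assumption and the strong maximum principle, $u_n\rightharpoonup0$.

Now let $w\ne0$ be one of the profiles in \eqref{prof1}, with parameters $\lambda_n,x_n$. Since $\tilde u_n\to w$ in $L^1_{loc}$ and $\tilde u_n$ vanishes outside $\Omega_n$, the sequences $\lambda_n$ and $\dist(x_n,\Omega)/\lambda_n$ are bounded. Since $u_n\rightharpoonup0$, we must have $\lambda_n\to0$.

Suppose that $\dist(x_n,\partial\Omega)/\lambda_n$ is bounded along a subsequence. After a rotation, $\Omega_n$ coincides in larger and larger balls with the epigraph of a function $g_n$, where the $g_n$ are uniformly Lipschitz and $g_n(0)$ is bounded. A subsequence of $(g_n)$ converges locally uniformly to a Lipschitz function $g$. Then $w$ vanishes below the graph of $g$ and solves the equation above it, against Theorem \ref{epigraph}.

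Hence the sets $\Omega_n$ exhaust $\R^N$, and $w$ is a positive solution in $\mathcal D^{1,p}(\R^N)$. By the classification \eqref{bubble} and by \eqref{kappa}, $\int w^q=\kappa$. It follows from \eqref{prof4} and \eqref{PS} that the number $k$ of profiles is finite and that $k=e$. Along a subsequence $x_{j,n}\to x_j\in\overline\Omega$, and \eqref{prof4} gives $u_n^q\,dx\rightharpoonup\kappa\sum_{j=1}^k\delta_{x_j}$. We conclude by the last property in \eqref{PS}.
\end{proof}

\section{Energy estimates}\label{sec3}

Let $K\subset\Omega$ be compact, let $R=\dist(K,\partial\Omega)$, and let $n(K)$ be the least number of balls of radius $R$ that cover $K$. The space of formal barycenters of order $k$ is the compact set
\[
\cB_k(K)=\Big\{\sum_{i=1}^kt_i\delta_{a_i}\,:\,a_i\in K,\ t_i\ge0,\ \sum_{i=1}^kt_i=1\Big\}\subset\mathcal M .
\]
For weights $t=(t_1,\dots,t_k)$ as above we set
\[
\Psi(t)=\Big(\sum_{i=1}^kt_i^{1+p'/N}\Big)^{-N/p'} .
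\]
By strict convexity, $\Psi(t)\le k$, with equality only if all the weights are equal to $1/k$.

Let $\rho_\eps=U_\eps^q\,\chi_{B_R}$, where $B_R=B_R(0)$. For $\sigma\in\cB_k(K)$ we define
\[
F_\eps(\sigma)=\Big(\frac{\rho_\eps*\sigma}{\|\rho_\eps\|_1}\Big)^{1/q'}\in X .
\]
This does not depend on $k$ or on the way $\sigma$ is written, and it is continuous in $\sigma$.

\begin{theorem}\label{energy}
There is an integer $C_0=C_0(N,p)\ge2$ such that the following holds with $m=C_0\,n(K)$.
\begin{itemize}
\item[(a)] As $\eps\to0$, uniformly for $k\le m$ and $\sigma=\sum_{i=1}^kt_i\delta_{a_i}\in\cB_k(K)$,
\[
E(F_\eps(\sigma))\le\Psi(t)+o(1)\qquad\text{and}\qquad\bd\big(\mu(F_\eps(\sigma)),\sigma\big)=o(1).
\]
\item[(b)] For all small $\eps$, we have $E(F_\eps(\sigma))<m$ for every $\sigma\in\cB_m(K)$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $\gamma=\frac{N-p}{p-1}$. We write $U(r)$ and $U_\eps(r)$ for the radial profiles. By \eqref{bubble}, $U^{q-1}\in L^1(\R^N)$, and for $|x|\ge1$
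\begin{equation}\label{decay}
U\asymp|x|^{-\gamma},\qquad|\nabla U|^p\asymp|x|^{-N-\gamma},\qquad U^q\asymp|x|^{-N-\gamma-p'} .
\end{equation}
In this proof the constants $C_1,c_1,c_2,L_0,L,\vartheta,r_0$ depend only on $N$ and $p$, and $\eps/R$ is small.\\

\noindent\emph{Step 1. The test functions.} Given $\sigma=\sum_{i=1}^k t_i\delta_{a_i}$, define $s_i\ge0$ by $s_i^{p-1}=t_i^{1/q'}$, and set
\[
f_i=s_i^{p-1}\big(U_\eps^{q-1}\chi_{B_R}\big)(\cdot-a_i),\qquad
\varphi_i=s_i\big(U_\eps(\cdot-a_i)-U_\eps(R)\big)^+,\qquad
f=\Big(\sum_if_i^{q'}\Big)^{1/q'} .
\]
Then $\varphi_i\in W^{1,p}_0(\Omega)$ and $f^{q'}=\rho_\eps*\sigma$. By \eqref{exponents},
\begin{equation}\label{sums}
\sum_is_i^p=\Psi(t)^{-p'/N}\le1 .
\end{equation}
For $\varphi\in W_0^{1,p}(\Omega)$ let
\[
I(\varphi)=\int_\Omega\Big(f\varphi-\frac1p|\nabla\varphi|^p\Big).
\]
Young's inequality gives $p'I(\varphi)\le\Phi(f)^{p'}$. Moreover $\Phi(F_\eps(\sigma))\ge\kappa^{-1/q'}\Phi(f)$, because $\|\rho_\eps\|_1\le\kappa$. Using \eqref{exponents} again, we get
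\begin{equation}\label{legendre}
E(F_\eps(\sigma))\le\Big(\frac{p'}{\kappa}\,I(\varphi)\Big)^{-N/p'}\qquad\text{whenever }I(\varphi)>0 .
\end{equation}
In particular, by \eqref{sums}, $E(F_\eps(\sigma))<\Psi(t)$ as soon as we find $\varphi$ such that
\begin{equation}\label{goal}
I(\varphi)>\frac\kappa{p'}\sum_is_i^p .
\end{equation}

We have $f_i\varphi_i-\frac1p|\nabla\varphi_i|^p=s_i^p\,e_\eps(\cdot-a_i)$, where
\[
e_\eps=\Big(U_\eps^{q}-U_\eps(R)\,U_\eps^{q-1}-\frac1p|\nabla U_\eps|^p\Big)\chi_{B_R}.
\]
Note that $U_\eps(R)\int U_\eps^{q-1}=U(R/\eps)\int U^{q-1}$. Hence \eqref{kappa} and \eqref{decay} give
\begin{equation}\label{loss}
\int e_\eps\ge\frac\kappa{p'}-C_1\Big(\frac\eps R\Big)^\gamma .
\end{equation}
By \eqref{decay} the gradient term dominates away from the core: there are $L_0\ge1$ and $c_1>0$ such that
\begin{equation}\label{tail}
-e_\eps(x)\ge c_1\,\eps^\gamma|x|^{-N-\gamma}\qquad\text{for }L_0\eps\le|x|<R .
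\end{equation}
Finally, again by \eqref{decay}, there is $\vartheta\in(0,\frac12)$ such that
\begin{equation}\label{theta}
U_\eps(\vartheta r)\ge4\,U_\eps(r/2)\qquad\text{for }r\ge\eps/\vartheta .
\end{equation}
We set $L=L_0/\vartheta$.\\

\noindent\emph{Step 2. Proof of {\rm(a)}, and of {\rm(b)} for unequal weights or overlapping bubbles.} Here $m$ can be any fixed integer. We take
\[
\varphi=\Big(\sum_i\varphi_i^p\Big)^{1/p}\qquad\text{and}\qquad\tilde f=\Big(\sum_if_i^{p'}\Big)^{1/p'} .
\]
H\"older's inequality for sums gives $\sum_if_i\varphi_i\le\tilde f\varphi$. It also gives $|\nabla\varphi|^p\le\sum_i|\nabla\varphi_i|^p$, which is the well-known hidden convexity of the Dirichlet integral (see \cite{BF}). Moreover $\tilde f\le f$, since $q'<p'$. Thus, by \eqref{loss},
\begin{equation}\label{lp}
I(\varphi)\ge\Big(\frac\kappa{p'}-C_1\Big(\frac\eps R\Big)^\gamma\Big)\sum_is_i^p+\int(f-\tilde f)\varphi ,
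\end{equation}
and the last term is nonnegative. With \eqref{sums} and \eqref{legendre} this proves the first assertion in (a). The second follows from
\[
\bd\big(\mu(F_\eps(\sigma)),\sigma\big)\le\|\rho_\eps\|_1^{-1}\int|x|\rho_\eps\to0 .
\]

Now let $k=m$. If $\max s_i>2\min s_i$, then $t$ stays at a fixed distance from $(1/m,\dots,1/m)$. So $\Psi(t)\le m-c$ with $c=c(N,p,m)>0$, and (b) follows from (a). From now on we assume that
\begin{equation}\label{comparable}
s_i\le2s_j\qquad\text{for all }i,j .
\end{equation}
In particular the $s_i$ are bounded below by a positive constant depending on $N,p,m$.

Suppose that $|a_i-a_j|\le L\eps$ for some $i\ne j$. In $B_\eps(a_i)$, all the entries of the vector $\eps^{N/q'}(f_1,\dots,f_m)$ are bounded above, and the $i$-th and $j$-th are bounded below, by positive constants depending on $N,p,m$. The $\ell^{p'}$ norm of a vector with two nonzero entries is strictly smaller than its $\ell^{q'}$ norm. By compactness, $f-\tilde f\ge c\,\eps^{-N/q'}$ in $B_\eps(a_i)$, where also $\varphi\ge c\,\eps^{-N/q}$. So the last term in \eqref{lp} is bounded below by a positive constant depending only on $N,p,m$, and \eqref{goal} holds for small $\eps$.\\

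\noindent\emph{Step 3. Proof of {\rm(b)} for separated bubbles.} It remains to consider the case in which \eqref{comparable} holds and $r_{ij}:=|a_i-a_j|>L\eps$ for all $i\ne j$. We now take
\[
\varphi=\max_i\varphi_i .
\]
Let $\Omega_i$ be the set of points of $\Omega$ at which $i$ is the smallest index with $\varphi_i=\varphi$. Almost everywhere in $\Omega_i$ we have $\nabla\varphi=\nabla\varphi_i$ and $f\varphi\ge f_i\varphi_i$. Therefore
\begin{equation}\label{max}
I(\varphi)\ge\sum_is_i^p\Big(\int e_\eps+\Gamma_i\Big),\qquad\Gamma_i:=-\int_{B_R(a_i)\setminus\Omega_i}e_\eps(x-a_i)\,dx .
\end{equation}

We claim that, for $i\neq j$,
\begin{equation}\label{dominate}
x\in B_{\vartheta r_{ij}}(a_i)\ \text{ and }\ \varphi_j(x)>0\quad\Longrightarrow\quad\varphi_i(x)>\varphi_j(x).
\end{equation}
Indeed $|x-a_j|\ge r_{ij}/2$, so $U_\eps(x-a_i)\ge4U_\eps(x-a_j)$ by \eqref{theta}. Also $U_\eps(R)<U_\eps(x-a_j)$, because $\varphi_j(x)>0$. Hence, by \eqref{comparable},
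\[
\varphi_i(x)\ge3s_iU_\eps(x-a_j)>s_jU_\eps(x-a_j)\ge\varphi_j(x).
\]

Since $\vartheta r_{ij}>L_0\eps$ and $\varphi_i>0$ in $B_{L_0\eps}(a_i)$, \eqref{dominate} shows that $B_{L_0\eps}(a_i)\subset\Omega_i$. So \eqref{tail} applies on the whole set $B_R(a_i)\setminus\Omega_i$, and $\Gamma_i\ge0$.

If moreover $r_{ij}\le R/2$ for some $j\ne i$, then $B_{\vartheta r_{ij}}(a_j)\subset B_{2r_{ij}}(a_i)\subset B_R(a_i)$. By \eqref{dominate}, with $i$ and $j$ interchanged, the first of these balls does not meet $\Omega_i$. Integrating \eqref{tail} over it, we obtain
\begin{equation}\label{gain}
\Gamma_i\ge c_2\Big(\frac\eps{r_{ij}}\Big)^\gamma .
\end{equation}

Fix $r_0\in(0,\frac12]$ such that $2^{-p-1}c_2\,r_0^{-\gamma}>C_1$, and fix an integer $C_0\ge2(1+2/r_0)^N$. A ball of radius $R$ contains at most $(1+2/r_0)^N$ points with mutual distances greater than $r_0R$. Since $m=C_0\,n(K)$, at least $m/2$ of the indices $i$ satisfy $r_{ij}\le r_0R$ for some $j\ne i$. By \eqref{comparable}, the sum of $s_i^p$ over these indices is at least $2^{-p-1}\sum_is_i^p$. Combining \eqref{max}, \eqref{loss} and \eqref{gain}, we get
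\[
I(\varphi)\ge\Big(\frac\kappa{p'}+\big(2^{-p-1}c_2\,r_0^{-\gamma}-C_1\big)\Big(\frac\eps R\Big)^\gamma\Big)\sum_is_i^p .
\]
This implies \eqref{goal}, and the proof is complete.
\end{proof}

\section{Existence of solutions}\label{sec4}

Let $\ell$ be a prime, $\F=\Z/\ell\Z$, and $d\ge1$. We work under the following hypothesis.
\begin{itemize}
\item[(H)] Either $\ell=2$ or $d$ is odd, and $K\subset\Omega$ is a compact polyhedron such that the map $H_d(K;\F)\to H_d(\Omega;\F)$ is not zero.
\end{itemize}

We denote by $H^*$ the Alexander--Spanier cohomology with coefficients in $\F$, by $H_c^*$ its compactly supported version, and by $\partial^*$ the connecting homomorphisms. We use their standard properties, for which we refer to \cite[Chapter 6]{Sp} and \cite[Chapter II]{Br}. In particular, every class on a closed subset of a metric space extends to a neighborhood, and $H^*(Y,Z)=H^*_c(Y\setminus Z)$ for a compact pair $(Y,Z)$.

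The set $\overline\Omega$ is a compact topological manifold with boundary. By the collar theorem \cite{Bro}, the inclusion $\Omega\subset\overline\Omega$ is a homotopy equivalence. So (H) provides a class $\omega\in H^d(\overline\Omega)$ and a simplicial $d$-cycle $z$ of $K$ with $\langle\omega,z\rangle\ne0$. We choose such a cycle with as few simplices as possible, and we call $V\subset K$ its support. Then $H_d(V;\F)$ is spanned by $z$. Otherwise $V$ would carry a nonzero cycle on which $\omega$ vanishes, and subtracting a multiple of it from $z$ would remove a simplex. Hence
\begin{equation}\label{V}
\dim V=d,\qquad H^d(V)\cong\F,\qquad\omega|_V\ne0 .
\end{equation}

Let $\mathcal K$ be an Eilenberg--MacLane complex $K(\F,d)$ that is an abelian topological group \cite{Mi}, and let $\iota$ be its fundamental class. Write $\omega=\phi^*\iota$ with $\phi:\overline\Omega\to\mathcal K$. We define $\omega_k\in H^d(\cS_k)$ as the pullback of $\iota$ under the continuous map
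\[
\cS_k\to\mathcal K,\qquad\frac1k\sum_{i=1}^k\delta_{x_i}\mapsto\sum_{i=1}^k\phi(x_i).
\]

Set $\cB_k=\cB_k(V)$, $\cB_0=\emptyset$ and $\cC_k=\cB_k\setminus\cB_{k-1}$. Thus $\cC_k$ consists of the measures with exactly $k$ atoms, and its dimension is
\[
d_k=k(d+1)-1 .
\]
Let $\beta_k:\cC_k\to\cS_k$ be the continuous map that replaces every weight by $1/k$, and let $\theta_k=\beta_k^*\omega_k\in H^d(\cC_k)$. We define recursively
\[
\xi_k\in H^{d_k}(\cB_k,\cB_{k-1})=H_c^{d_k}(\cC_k)\qquad\text{and}\qquad\zeta_k\in H^{d_k}(\cB_k)
\]
by letting $\zeta_k$ be the image of $\xi_k$, and
\begin{equation}\label{recursion}
\xi_1=\omega|_V,\qquad\xi_k=\theta_k\smile\partial^*\zeta_{k-1}\quad\text{for }k\ge2 .
\end{equation}
The next lemma is a cohomological form of the cap product formula of \cite{BC}.

\begin{lemma}\label{nonzero}
Under {\rm(H)}, $\xi_k\ne0$ for every $k\ge1$.
\end{lemma}

\begin{proof}
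Inside an open $d$-simplex of $V$ we choose pairwise disjoint closed $d$-simplices, with interiors $D_1,D_2,\dots$ Each $D_i$ is open in $V$. The map $H_c^d(D_i)\to H^d(V)$ is not zero, as one sees by pairing with $z$, so it is an isomorphism by \eqref{V}. The set
\[
O_k=\Big\{\sum_{i=1}^kt_i\delta_{a_i}\in\cB_k\,:\,a_i\in D_i,\ t_i>0\Big\}\subset\cC_k
\]
is open in $\cB_k$ and homeomorphic to $\R^{d_k}$.\\

\noindent\emph{Step 1. The class $\xi_k$ is the image of a generator of $H_c^{d_k}(O_k)$.} For $k=1$ this follows from \eqref{V}. Assume that it holds for $k-1$, with generator $o$. The set
\[
\cG=\{\sigma\in\cB_k\,:\,\sigma(D_i)>0\ \text{ for all }i\le k-1\}
\]
is open in $\cB_k$, and $\cG\cap\cB_{k-1}=O_{k-1}$. Put $\cG'=\cG\cap\cC_k$, and let $\alpha\in H_c^{d_{k-1}+1}(\cG')$ be the image of $o$ under the connecting homomorphism of the pair $(\cG,O_{k-1})$. By naturality, $\partial^*\zeta_{k-1}$ is the image of $\alpha$ in $H^*_c(\cC_k)$. So $\xi_k$ is the image of $\theta_k|_{\cG'}\smile\alpha$.

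Let $Y=O_{k-1}\times(0,1)$. The map $(b,\sigma,s)\mapsto(1-s)\sigma+s\delta_b$ identifies $\overline D_k\times Y$ with a closed subset of $\cG'$, and $D_k\times Y$ with $O_k$. For fixed $b\in D_k$, it also identifies $O_{k-1}\times[0,1)$ with a closed subset of $\cG$ that meets $\cB_{k-1}$ in $O_{k-1}\times\{0\}$. Since $H_c^*(O_{k-1}\times[0,1))=0$, the connecting homomorphism of this subset is an isomorphism. Hence $\alpha$ restricts to a generator of $H_c^{d_{k-1}+1}(\{b\}\times Y)$. As $\overline D_k$ is compact and contractible,
\begin{equation}\label{alpha}
\alpha|_{\overline D_k\times Y}\ \text{ generates }\ H_c^{d_{k-1}+1}(\overline D_k\times Y).
\end{equation}

Next, $\omega|_V$ comes from a generator of $H^d(V,V\setminus D_k)$. Therefore $\phi|_V$ is homotopic to a map $\phi'$ that equals $0$ outside $D_k$ and represents this generator. The class $\theta_k$ is then the pullback of $\iota$ under
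\[
\sigma\mapsto\sum_{a\in\supp\sigma}\phi'(a).
\]
This map equals $0$ on $\cG'\setminus O_k$, because an element of $\cG'$ with an atom in $D_k$ belongs to $O_k$. On $\overline D_k\times Y$ it equals $\phi'(b)$. Thus $\theta_k|_{\cG'}$ lifts to a class $\theta'\in H^d(\cG',\cG'\setminus O_k)$ whose restriction to $(\overline D_k,\partial D_k)\times Y$ is the pullback of a generator of $H^d(\overline D_k,\partial D_k)$.

The product $\theta'\smile\alpha$ belongs to $H_c^{d_k}(\cG',\cG'\setminus O_k)=H_c^{d_k}(O_k)$. Restriction to $(\overline D_k,\partial D_k)\times Y$ is an isomorphism on this group. By \eqref{alpha} and the K\"unneth formula, $\theta'\smile\alpha$ is a generator. This completes the induction.\\

\noindent\emph{Step 2. The map $H_c^{d_k}(O_k)\to H_c^{d_k}(\cC_k)$ is not zero.} Let $\Delta$ be the open simplex of dimension $k-1$, and let $\widetilde\cC_k\subset V^k\times\Delta$ be the open subset on which the $k$ points are distinct. The natural map $\pi:\widetilde\cC_k\to\cC_k$ is a regular covering, whose group is the symmetric group $\mathfrak S_k$. The set $\widetilde O_k=D_1\times\dots\times D_k\times\Delta$ is one of the sheets over $O_k$. Consider the equivariant map
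\[
\Lambda:\ H_c^{d_k}(\widetilde\cC_k)\to H_c^{d_k}(V^k\times\Delta)=H^d(V)^{\otimes k}\otimes H_c^{k-1}(\Delta)\cong\F .
\]
A transposition acts on the target by $(-1)^{d+1}$, which equals $1$ in $\F$ by (H). So $\Lambda$ is invariant under $\mathfrak S_k$. By the K\"unneth formula it does not vanish on the image of $H_c^{d_k}(\widetilde O_k)$.

Summation over the fibers gives an exact sequence of sheaves on $\cC_k$,
\[
\bigoplus_{g\in\mathfrak S_k}\pi_*\F\xrightarrow{\ \sum(g-1)\ }\pi_*\F\longrightarrow\F\longrightarrow0 .
\]
The functor $H_c^{d_k}(\cC_k;\,\cdot\,)$ is right exact, since $\dim\cC_k=d_k$. Hence the transfer identifies $H_c^{d_k}(\cC_k)$ with the coinvariants of $H_c^{d_k}(\widetilde\cC_k)$. It sends the image of $H_c^{d_k}(\widetilde O_k)$ onto that of $H_c^{d_k}(O_k)$. Therefore $\Lambda$ descends to a linear form on $H_c^{d_k}(\cC_k)$ that does not vanish on $\xi_k$.
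\end{proof}

We can now prove the existence result, together with the energy bound.

\begin{theorem}\label{existence}
Let $1<p<N$, let $\Omega$ be a bounded Lipschitz domain, and assume {\rm(H)}. Then $\mathcal P^*_\Omega$ has a solution $u$ with
\[
\int_\Omega|\nabla u|^p<C_0\,n(K)\,S^{N/p},
\]
where $C_0$ depends only on $N$ and $p$, and $n(K)$ is the least number of balls of radius $\dist(K,\partial\Omega)$ that cover $K$.
\end{theorem}

\begin{proof}
Let $m=C_0\,n(K)$ be as in Theorem \ref{energy}. Suppose that there is no solution with $\|\nabla u\|_p^p<m\kappa$, so that Theorem \ref{compactness} applies.\\

\noindent\emph{Step 1. Choice of the parameters.} We first fix $\eta>0$ such that, for every $k\le m-1$, the class $\omega_k$ extends to
\[
\cN_k=\{\nu\in\mathcal M\,:\,\bd(\nu,\cS_k)<\eta\}.
\]
We still call the extension $\omega_k$. Then we fix $\tau\in(0,\frac14)$ so small that, for $1\le k\le m-1$, for $f\in X$ and for weights $t=(t_1,\dots,t_k)$,
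\begin{gather}
E(f)<k+\tau\ \text{ and }\ E(Tf)>k-2\tau\quad\Longrightarrow\quad\mu(f)\in\cN_k,\label{select}\\
\Psi(t)>k-3\tau\quad\Longrightarrow\quad\diam(\Omega)\sum_{i=1}^k\Big|t_i-\frac1k\Big|<\frac\eta2 .\label{weights}
\end{gather}
The first requirement can be met by Theorem \ref{compactness}, since $E(Tf)\le E(f)$. The second can be met because $\Psi$ attains its maximum $k$ only at equal weights. We set
\[
W_k=\{f\in X\,:\,E(f)<k+\tau\}.
\]

Let $2\le k\le m$ and $c<k$. By Theorem \ref{compactness}, $E(f)-E(Tf)$ has a positive lower bound on the set $\{k-1+\tau\le E\le c\}$. Consequently
\begin{equation}\label{descend}
T^n(\{E\le c\})\subset W_{k-1}\qquad\text{for some }n .
\end{equation}

Finally, by Theorem \ref{energy} we can fix $\eps$ so small that $F=F_\eps:\cB_m\to X$ satisfies, for $\sigma=\sum_{i=1}^kt_i\delta_{a_i}$ and $k\le m$,
\begin{equation}\label{F}
E(F(\sigma))<\Psi(t)+\tau,\qquad\bd\big(\mu(F(\sigma)),\sigma\big)<\frac\eta2,\qquad E(F(\sigma))<m .
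\end{equation}
In particular $F(\cB_k)\subset W_k$. We denote by $F_k:\cB_k\to W_k$ the restriction of $F$.\\

\noindent\emph{Step 2. For $1\le k\le m-1$ there is $Z_k\in H^{d_k}(W_k)$ with $F_k^*Z_k=\zeta_k$.} The open sets
\[
A_k=\{f\in W_k\,:\,E(Tf)>k-2\tau\},\qquad W_k'=\{f\in W_k\,:\,E(Tf)<k-\tau\}
\]
cover $W_k$. By \eqref{select}, $\mu$ maps $A_k$ into $\cN_k$, so that $\mu^*\omega_k\in H^d(A_k)$ is defined. Their preimages
\[
\mathcal A=F_k^{-1}(A_k),\qquad\mathcal U=F_k^{-1}(W_k')
\]
form an open cover of $\cB_k$. Since $E\circ F<k-1+\tau<k-2\tau$ on $\cB_{k-1}$, we have $\cB_{k-1}\subset\mathcal U$ and $\mathcal A\subset\cC_k$.

If $\sigma\in\mathcal A$, then its weights satisfy $\Psi(t)>k-3\tau$, by \eqref{F}. From \eqref{weights} and \eqref{F} we get $\bd(\mu(F(\sigma)),\beta_k(\sigma))<\eta$. The segment joining these two measures therefore lies in $\cN_k$. So $\mu\circ F$ and $\beta_k$ are homotopic as maps from $\mathcal A$ to $\cN_k$, and
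\begin{equation}\label{compatible}
F_k^*\mu^*\omega_k=\theta_k|_{\mathcal A}.
\end{equation}

For $k=1$ we have $A_1=W_1$, because $E\ge1$. Then $\mathcal A=\cB_1$, and by \eqref{compatible} we can take $Z_1=\mu^*\omega_1$.

Let now $2\le k\le m-1$, and suppose that $Z_{k-1}$ has been found. By \eqref{descend} with $c=k-\tau$, some iterate $T^n$ maps $W_k'$ into $W_{k-1}$. Put
\[
Z'=(T^n)^*Z_{k-1}\in H^{d_{k-1}}(W_k').
\]
By Lemma \ref{homotopy}, $T^n\circ F_{k-1}$ is homotopic to $F_{k-1}$ in $W_{k-1}$. Hence the pullback of $Z'$ to $\cB_{k-1}$ is $\zeta_{k-1}$. Using the excision isomorphism $H^*(W_k,W_k')\cong H^*(A_k,A_k\cap W_k')$, we define
\[
\Xi=\mu^*\omega_k\smile\partial^*Z'\in H^{d_k}(W_k,W_k').
\]
We pull this class back to
\[
H^*(\cB_k,\mathcal U)\cong H^*(\cC_k,\cC_k\cap\mathcal U)\cong H^*(\mathcal A,\mathcal A\cap\mathcal U),
\]
where both isomorphisms are excisions. By \eqref{compatible} we obtain $F_k^*\Xi=\theta_k\smile F_k^*\partial^*Z'$.

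The set $\cC_k\setminus\mathcal U$ is compact, so there is a natural map
\[
H^*(\cC_k,\cC_k\cap\mathcal U)\to H_c^*(\cC_k)=H^*(\cB_k,\cB_{k-1}).
\]
It commutes with multiplication by $\theta_k$, and it sends $F_k^*\partial^*Z'$ to $\partial^*\zeta_{k-1}$. By \eqref{recursion}, it sends $F_k^*\Xi$ to $\xi_k$. Therefore the image $Z_k$ of $\Xi$ in $H^{d_k}(W_k)$ satisfies $F_k^*Z_k=\zeta_k$.\\

\noindent\emph{Step 3. Conclusion.} Since $\cB_m$ is compact, the last inequality in \eqref{F} gives $F(\cB_m)\subset\{E\le c\}$ for some $c<m$. By \eqref{descend}, $T^n\circ F$ maps all of $\cB_m$ into $W_{m-1}$ for some $n$. By Lemma \ref{homotopy} and Step 2, the class
\[
(T^n\circ F)^*Z_{m-1}\in H^{d_{m-1}}(\cB_m)
\]
restricts to $\zeta_{m-1}$ on $\cB_{m-1}$. The exact sequence of the pair $(\cB_m,\cB_{m-1})$ then gives $\partial^*\zeta_{m-1}=0$. So $\xi_m=0$ by \eqref{recursion}, which contradicts Lemma \ref{nonzero}.
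\end{proof}

\begin{proof}[\underline{Proof of Theorem \ref{main}}]
The group $H_j(\Omega;\Z)$ is finitely generated, because $\Omega$ is homotopy equivalent to the compact manifold $\overline\Omega$. We apply the universal coefficient theorem. If this group has a cyclic summand that is infinite or of even order, then $H_j(\Omega;\Z/2\Z)\ne0$, and we take $\ell=2$ and $d=j$. Otherwise it has $\ell$-torsion for some odd prime $\ell$. Then both $H_j(\Omega;\Z/\ell\Z)$ and $H_{j+1}(\Omega;\Z/\ell\Z)$ are nonzero, and we let $d$ be the odd number among $j$ and $j+1$. In both cases a nonzero class of $H_d(\Omega;\F)$ is carried by a finite union $K\subset\Omega$ of closed dyadic cubes. So (H) holds, and Theorem \ref{existence} provides a solution.

Finally, let $N\le3$ and suppose that $H_j(\Omega;\Z)=0$ for all $j\ge1$. By Poincar\'e--Lefschetz duality, the closed manifold $\partial\Omega$ has the homology of the sphere of dimension $N-1\le2$, and hence it is a sphere. Being locally a graph, it is locally flat. By the generalized Schoenflies theorem \cite{Bro}, $\overline\Omega$ is homeomorphic to a closed ball, so $\Omega$ is contractible. This proves the last assertion.
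\end{proof}

\end{document}
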